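\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\bbox{\hfill\quad\rule{4pt}{8pt}\bigbreak}
\newcommand\vol{\operatorname{vol}}
\newcommand\T{\mathcal{T}}
\newcommand\Gr{\mathcal{G}}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Rooted grid minors with a nearly optimal bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Marx, Seymour and Wollan proved that if $k\le g$, and a set $Z$ of $k$ vertices cannot be cut off from a tangle of large order by fewer
than $k$ vertices, then there is a $g\times g$ grid minor with $Z$ on its outside. We show that order $g^2(\log g)^{O(1)}$ is large enough,
for every $k\le g$. This is best possible apart from the power of the logarithm. In particular, tree-width $g^2(\log g)^{O(1)}$ forces a
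$g\times g$ grid minor; the best previous bound was $g^6(\log g)^{O(1)}$.
\end{abstract}

\section{Introduction}
Graphs are finite and may have loops and parallel edges, and $\log$ means $\log_2$. If $A,B$ are edge-disjoint subgraphs with union $G$,
we call $(A,B)$ a {\em separation} of $G$, and $|V(A\cap B)|$ its {\em order}. A set $\T$ of separations, each of order less than $\theta$,
is a {\em tangle of order $\theta$} if
\begin{itemize}
\item it contains $(A,B)$ or $(B,A)$ whenever $(A,B)$ has order less than $\theta$;
\item no three of its members $(A_i,B_i)$ satisfy $A_1\cup A_2\cup A_3=G$; and
\item none of its members $(A,B)$ satisfies $V(A)=V(G)$.
\end{itemize}
We call $A$ the {\em small side} of $(A,B)\in\T$. A {\em model} $\eta$ of $H$ in $G$ consists of disjoint non-null connected subgraphs
$\eta(v)$ $(v\in V(H))$, the {\em branch sets}, and distinct further edges $\eta(e)$ $(e\in E(H))$, where $\eta(uv)$ joins $\eta(u)$ to $\eta(v)$.
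For $F\subseteq V(H)$, $\eta(F)$ is the set of vertices in the branch sets of members of $F$. We write $\Gr_g$ for the $g\times g$ grid, and
$v_{ij}$ for its vertex in row $i$ and column $j$. The {\em outer} vertices are those in the first or last row or column.

Marx, Seymour and Wollan~\cite{MSW} proved the following rooted version of the grid theorem of Robertson and Seymour~\cite{GM5,GM10}
(they note that a form of it is implicit in~\cite{reed}).

\begin{thm}\label{old}
If $1\le k\le g$, there is a number $K$ for which the following holds. Let $\T$ be a tangle in $G$ of order at least $K$, and let $Z$ be a set
of $k$ vertices that is not included in the small side of any member of $\T$ of order less than $k$. Then $\Gr_g$ has a model $\eta$ in $G$ such that
\begin{itemize}
\item each of $\eta(v_{11}),\ldots,\eta(v_{k1})$ contains a vertex of $Z$; and
\item no member of $\T$ of order less than $g$ has $\eta(R)$ in its small side, for any row $R$.
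\end{itemize}
\end{thm}

Their proof begins with an unrooted grid of side more than $k(g+2k)$, so its value of $K$ depends on the bound in the grid theorem.
The tree-width known to force a $\Gr_g$ minor, ignoring logarithmic factors, was brought down to $g^{98}$ by Chekuri and Chuzhoy~\cite{CC16},
later to $g^9$ by Chuzhoy and Tan~\cite{CT}, and recently to $g^6$ by Hajiaghayi~\cite{Haj}. The last of these leads to a value of $K$ of about
$(kg)^6$. We prove:

\begin{thm}\label{main}
There is a constant $b$ such that \ref{old} holds with $K=\lceil g^2(\log 4g)^b\rceil$, for all $k,g$ with $1\le k\le g$.
\end{thm}

A graph of tree-width $w$ has a tangle of order at least $2w/3$, so the case $k=1$ gives:

\begin{thm}\label{unrooted}
There is a constant $b'$ such that every graph of tree-width at least $g^2(\log 4g)^{b'}$ has a $\Gr_g$ minor.
\end{thm}

Robertson, Seymour and Thomas~\cite{RST} showed that some graphs of tree-width $\Omega(g^2\log g)$ have no $\Gr_g$ minor. Thus the exponent
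two is correct, both in \ref{unrooted} and (for every $k$) in \ref{main}, and the conjecture in~\cite{DHK} that the truth is cubic is false.
It was suggested in~\cite{RST} that $O(g^2\log g)$ suffices. We do not prove that: our constant $b$ is large, and the correct power of the
logarithm remains open.

Here is the idea. The grid $\Gr_g$ can be assembled from $(g/c)^2$ copies of $\Gr_c$ (``tiles'') and $O(g^2/c)$ disjoint paths with prescribed ends.
We show that in a tangle of order $\theta$, either a tile of side $2c$ can be found cheaply, or about $\theta/c$ prescribed pairs can be joined by
disjoint paths. So we collect tiles for $c=1,2,4,\ldots$, and if we ever fail, the failure provides the paths that join up the previous tiles.
The members of $Z$ are attached by $k$ more such paths. Section 2 contains lemmas about tangles, sections 3 and 4 prove the alternative
just described, and section 5 builds the grid.

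\section{Tangles and minors}
We need the following facts from~\cite{GM10}.
\begin{itemize}
\item If $G$ has tree-width $w$, the largest order $\theta$ of a tangle in $G$ satisfies $\theta\le w+1\le 3\theta/2$.
\item Given a tangle $\T$ of order $\theta$, a set $X$ of at most $\theta$ vertices is {\em free} if it is not included in the small side of a member
of order less than $|X|$. The free sets are the independent sets of a matroid. The rank of $Y$ is the least order of a member of $\T$ with $Y$
in its small side, or $\theta$ if there is none.
\item Given a model $\eta$ of $H$ in $G$, a separation $(A,B)$ of $G$ yields a separation $(A',B')$ of $H$ of no greater order, where $A'$ consists
of the vertices whose branch sets meet $A$ and the edges $e$ with $\eta(e)\in E(A)$, and $B'$ is defined similarly. In this way a tangle of order
at least two in $H$ {\em induces} a tangle of the same order in $G$.
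\item $K_m$ has a tangle of order $\lceil 2m/3\rceil$, whose members $(A,B)$ satisfy $V(B)=V(K_m)$; and $\Gr_m$ has a tangle of order $m$, in
which no small side includes a row or a column. We always use these tangles for these graphs.
\end{itemize}

Our first lemma makes a minor point to the right tangle. There is a similar reduction for walls in~\cite{KTW}.

\begin{thm}\label{local}
Let $\T$ be a tangle of order $\theta$ in $G$. Then $G$ has a subgraph $G'$ of tree-width at least $\theta/3-1$ with the following property.
For every model in $G'$ of a graph $H$, and every tangle of order $m\ge2$ in $H$, the tangle induced in $G$ agrees with $\T$ on all separations of
order less than $m/2$.
\end{thm}
\Proof
Let $X$ be free, with $|X|=\theta$. The small side of a member of $\T$ of order $x$ contains at most $x$ vertices of $X$. By Menger's theorem,
$X$ is {\em linked}: any two of its subsets of the same size $j$ are joined by $j$ disjoint paths. Let $G'$ be a minimal subgraph including $X$
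in which $X$ is linked. Every separation of $G'$ of order $x$ has a side with at most $x$ vertices of $X$. This defines a tangle of order
$\lceil\theta/3\rceil$ in $G'$, and gives the bound on tree-width.
\step{1}{No tangle of $G'$ has a member $(A,B)$ with $X\subseteq V(A)$.}
Suppose that $\T'$ has such a member. Choose it with minimum order $x$, and then with $V(A)$ maximal, and let $S=V(A\cap B)$. There is a
vertex $v\notin V(A)$, and by the minimality of $G'$ some edge $e$ is incident with $v$.

We claim that any two disjoint sets $Z_1,Z_2\subseteq S$ of the same size $j$ are joined by $j$ disjoint paths of $B\setminus e$ that avoid
$S_0=S\setminus(Z_1\cup Z_2)$. If not, $B$ has a separation $(B_1,B_2)$ with $Z_i\subseteq V(B_i)$, such that $V(B_1\cap B_2)$ consists of $v$, $S_0$
and fewer than $j$ other vertices. Both $(A\cup B_1,B_2)$ and $(A\cup B_2,B_1)$ have order at most $1+(x-2j)+(j-1)+j=x$. One of them belongs to $\T'$,
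since $A\cup B_1\cup B_2=G'$, and this contradicts the choice of $(A,B)$.

Now take disjoint directed paths between two subsets of $X$. Their maximal subpaths in $B$ with at least one edge run from some $Z_1\subseteq S$ to a
disjoint set $Z_2\subseteq S$. Replace these subpaths by those given by the claim, and discard any cycles that arise. This shows that $X$ is linked in
$G'\setminus e$, a contradiction. This proves (1).

\medskip
Let $\T'$ be the tangle induced in $G'$. By (1), $m\le\theta$. Suppose that $(B,A)\in\T$ has order $x<m/2$, and $(A\cap G',B\cap G')\in\T'$.
Adding to $A\cap G'$ the at most $x$ vertices of $X\cap V(B)$ yields a member of $\T'$ contrary to (1). This proves \ref{local}.~\bbox

The next lemma adapts the reduction used in~\cite{MSW}.

\begin{thm}\label{root}
Let $\eta$ be a model of $H$ in $G$ whose branch sets are trees. Fix a tangle in $H$ of order more than $z\ge1$, and let $Z$ be a free set of size $z$
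in the induced tangle. By deleting edges not used by $\eta$, and contracting edges of branch sets, we can obtain a graph $G^*$, with induced tangle
$\T^*$, such that
\begin{itemize}
\item the members of $Z$ remain distinct, and $Z$ is free in $\T^*$; and
\item there exists $(A,B)\in\T^*$ of order $z$ with $Z\subseteq V(A)$, such that every vertex not in $A$ is an entire branch set, and is incident
only with edges of the form $\eta(e)$.
\end{itemize}
\end{thm}
\Proof
Delete and contract for as long as the first bullet can be maintained. Let $\mathcal S$ be the set of members of $\T^*$ of order $z$ with $Z$ in the
small side; it is nonempty. If $(A_1,B_1),(A_2,B_2)\in\mathcal S$, then $(A_1\cap A_2,B_1\cup B_2)$ has order at least $z$ since $Z$ is free, and so
$(A_1\cup A_2,B_1\cap B_2)\in\mathcal S$ by submodularity. Thus some $(A,B)\in\mathcal S$ has a small side including all the others.

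Let $f$ be an edge not of the form $\eta(e)$. We claim that both ends of $f$ are in $A$, and may assume that they are not both in $Z$. Contracting $f$
(if it is in a branch set) or deleting $f$ (otherwise) creates a member of the induced tangle of order less than $z$ with $Z$ in its small side.
On restoring $f$, and putting it and its ends in the small side, we raise the order by at most one, and so obtain a member of $\mathcal S$.
This proves the claim. Also, $A$ contains every isolated vertex that is in no branch set. This proves \ref{root}.~\bbox

We apply this to cliques and to grids. The first application is essentially from~\cite{GM13}.

\begin{thm}\label{clique}
Let $Z$ be free in the tangle induced by a model of $K_m$ in $G$, where $m>2|Z|$. Then $G$ has $|Z|$ disjoint connected subgraphs, each containing a
vertex of $Z$, every two of which are joined by an edge.
\end{thm}
\Proof
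Apply \ref{root}, with $z=|Z|$. At most $z$ branch sets meet $A$, so the vertices not in $A$ form a clique $Q$ of more than $z$ branch sets.
No member of $\T^*$ of order less than $z$ has $Q$ or $Z$ in its small side. Hence there are $z$ disjoint paths of $G^*$ from $Z$ to $Q$.
Undoing the contractions proves \ref{clique}.~\bbox

\begin{thm}\label{tile}
Let $Z$ be a free set of size $16c$ in the tangle induced by a model of $\Gr_{640c}$ in $G$. Then $\Gr_c$ has a model in $G$ in which the branch set of
every outer vertex meets $Z$.
\end{thm}
\Proof
Apply \ref{root}, with $z=16c$, and regard $V_0=V(G^*)\setminus V(A)$ as a set of vertices of the grid. Let $D$ be the set of grid vertices whose branch
sets meet $A\cap B$. Then $|D|\le z$, and all grid neighbours of $V_0$ lie in $V_0\cup D$. Every column meets $V_0$, so every column disjoint from $D$
lies in $V_0$.

Divide the grid into twenty strips of $2z$ consecutive columns, and choose a strip $\Sigma$ with at most $z/20$ vertices of $D$. At least $z$ of its
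columns avoid $D$; let $Q$ be one. As in \ref{clique}, there are $z$ disjoint paths of $G^*$ from $Z$ to $Q$. Stop each at its first vertex in
$\Sigma\cap V_0$. That vertex has a grid neighbour in $\Sigma\cap D$, or lies in the first or last column of $\Sigma$. The former happens for at most
$z/5$ paths, so we may assume that at least $2z/5$ paths end in the first column of $\Sigma$.

At least $4c$ of these end in rows of $\Sigma$ that avoid $D$. Such rows meet $Q$, and so lie in $V_0$. These rows and paths, and $4c$ columns of
$\Sigma$ avoiding $D$, give a model of $\Gr_{4c}$ in which each branch set of the first column meets $Z$. Finally, in $\Gr_{4c}$ take the subgrid on rows
$2c+1,\ldots,3c$ and columns $c+1,\ldots,2c$. The four quarters of the first column, from the top down, can be joined by nested paths to its right, top,
left and bottom sides respectively. This proves \ref{tile}.~\bbox

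\section{Linking terminals}
We need three known results, due respectively to Chen, Kleinberg, Lov\'asz, Rajaraman, Sundaram and Vetta~\cite{conf}, to Karger and Stein~\cite{KS},
and to Khandekar, Rao and Vazirani~\cite{KRV}.

\begin{thm}\label{confluent}
Let a digraph have $n$ sinks, and a nonnegative demand at each vertex. Suppose that some flow sends all demands to the sinks, in such a way that
demand plus inflow is at most $M$ at every vertex. Then there are disjoint trees directed towards the sinks, covering all vertices of positive demand,
each of total demand at most $(1+\ln n)M$.
\end{thm}

\begin{thm}\label{cuts}
If all cuts of an $n$-vertex graph have at least $\lambda>0$ edges, then for each integer $j\ge1$, at most $n^{2j}$ cuts have at most $j\lambda$ edges.
\end{thm}

\begin{thm}\label{game}
Let $V$ be a set of even size $n\ge2$. In each round of a game, we split $V$ into two halves, and an opponent chooses a perfect matching between them.
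We can ensure that after $O(\log^2n)$ rounds, every $Y\subseteq V$ with $|Y|\le n/2$ is left by at least $|Y|/2$ edges of the matchings.
\end{thm}

We also use Chernoff's bounds: if $\xi$ is a sum of independent random variables with values in $[0,u]$, and has mean $\mu$, then
$\Pr(\xi\ge x)\le2^{-x/u}$ for $x\ge6\mu$, and $\Pr(\xi\le\mu/2)\le e^{-\mu/(8u)}$.

A {\em network} is a connected graph $J$ with a set of {\em terminals}, each attached to a vertex and contributing one to its degree.
For $S\subseteq V(J)$, let $\vol(S)$ be the sum of the degrees in $S$, let $\tau(S)$ be the number of terminals attached to $S$, and let $\delta(S)$ be the
set of edges between $S$ and its complement $\bar S$. The next result says that if small sets expand, then terminals can be linked in any pattern.

\begin{thm}\label{router}
Let $L$ be a sufficiently large integer. Let $J$ be a network with all degrees at most $\Delta$ and with $\vol(V(J))\le2^L$, such that for every
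$S\subseteq V(J)$,
\begin{itemize}
\item[(i)] $100|\delta(S)|\ge\min(\tau(S),\tau(\bar S))$; and
\item[(ii)] $100|\delta(S)|\ge\min(\vol(S),\vol(\bar S),L^{30}\Delta)$.
\end{itemize}
Let $X_1,Y_1,\ldots,X_n,Y_n$ be disjoint sets of terminals, each of size $L^{31}\Delta$. Then there are disjoint paths $P_1,\ldots,P_n$ of $J$, where
$P_i$ joins a terminal in $X_i$ to a terminal in $Y_i$.
\end{thm}
\Proof
We may assume that $n\ge1$, and so $\vol(V(J))\ge2L^{31}\Delta$. Let $p=L^{16}\Delta$. A {\em port} is a connected set of vertices with volume between $p/2$
and $p$, and a {\em switch} is a collection of $L^{11}$ disjoint ports, every two joined by an edge. The proof of the first step follows Plotkin, Rao and
Smith~\cite{PRS}.
\step{1}{If $S$ includes no switch and $\vol(S)>L^{30}\Delta$, then $S$ can be partitioned into two sets, each of volume at most $\frac34\vol(S)$, with at
most $\vol(S)/L^2$ edges between them.}
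We maintain a partition of $S$ into sets $Y,Q$ and some pairwise adjacent ports, with at most $\vol(Y)/(2L^2)$ edges between $Y$ and $Q$. Initially $Q=S$.
While $\vol(Q)>\frac34\vol(S)$, perform the first of the following that applies.
\begin{itemize}
\item If some port has no neighbour in $Q$, move it into $Y$.
\item If two vertices have distance more than $2L^4$ in $J[Q]$, the ball of radius $L^4$ in $J[Q]$ about one of them has volume at most $\vol(Q)/2$.
Some smaller concentric ball $N$ has at most $\vol(N)/(2L^2)$ edges to $Q\setminus N$, because $(1+1/(2L^2))^{L^4}>2^L$. Move $N$ into $Y$.
\item Otherwise, since there are fewer than $L^{11}$ ports, some nonempty connected subset of $Q$ with at most $L^{16}$ vertices contains a neighbour
of each of them. Enlarge it within $Q$, one vertex at a time, until it is a port, and remove it from $Q$.
\end{itemize}
Each move shrinks $Q$, or reduces the number of ports and leaves $Q$ alone, so the process stops. No move removes more than half the volume of $Q$, so at
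the end $\vol(Q)\ge\frac38\vol(S)$. The ports have total volume at most $L^{27}\Delta\le\vol(S)/(2L^2)$, and so $Q$ and $S\setminus Q$ are as required.
This proves (1).
\step{2}{If $S$ includes no switch, then $|\delta(S)|\ge\vol(S)/200$.}
Apply (1) recursively until all sets have volume at most $L^{30}\Delta$. The recursion has depth at most $3L$, so it cuts at most $3\vol(S)/L$ edges.
Summing (ii) over the final sets gives $\vol(S)/100\le|\delta(S)|+6\vol(S)/L$. This proves (2).

\medskip
Take a maximal collection of disjoint switches; it is nonempty by (2). By (2) and the max-flow min-cut theorem, there is a flow in which every vertex
outside the switches sends its degree to the switches, and each edge carries at most $200$. Contract each port to a sink, and apply \ref{confluent} with
$M=200p$. We deduce that the ports can be enlarged to connected sets that partition $V(J)$, each of volume at most $p'=L^{18}\Delta$.
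From now on ``port'' and ``switch'' refer to the enlarged sets.

Let $\Gamma$ be obtained from $J$ by contracting each switch to a vertex and deleting loops. By (ii), every cut of $\Gamma$ has at least
$\lambda=L^{27}\Delta/200$ edges. We now split $\Gamma$ randomly into many well-connected graphs, as in Rao and Zhou~\cite{RZ}.
\step{3}{There are $2n$ terminals (``representatives''), one in each $X_i$ and each $Y_i$, and disjoint sets $E_1,\ldots,E_{L^7}\subseteq E(\Gamma)$, such
that no port is incident with two of all these terminals and edges, and every cut of $\Gamma$ has a side on which the number of representatives is at
most the number of edges of each $E_j$ in the cut.}
Let $\Lambda=100L^7p'$, so that $\lambda/\Lambda=L^2/20000$. All the following choices are uniform and independent. First choose $2L$ terminals, with
repetition, from each of the $2n$ sets. Then perform $L^7$ rounds, each consisting of $\lfloor|E(\Gamma)|/\Lambda\rfloor$ choices of an edge of $\Gamma$.
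A choice {\em touches} the one or two ports incident with it. An edge chosen in round $j$ is put in $E_j$ if neither of its ports was touched earlier.
The expected number of times that a given port is touched is at most $2L^{-12}$ for the terminals, and at most $1/100$ for the edges.

Fix a cut $F$ of $\Gamma$, with $f$ edges. Let $\xi$ be the sum, over all choices, of the number of edges of $F$ incident with a port touched by that choice.
Its terms are at most $2p'$, and its mean is at most $f/12$, so $\Pr(\xi\ge f/2)\le2^{-f/(4p')}$. As long as at most half the edges of $F$ have a touched
port, each choice in round $j$ adds an edge of $F$ to $E_j$ with conditional probability at least $f/(2|E(\Gamma)|)$. By comparison with a binomial variable of mean
at least $f/(4\Lambda)$,
$$\Pr\bigl(\xi<f/2\mbox{ and }|E_j\cap F|<f/(8\Lambda)\bigr)\le e^{-f/(32\Lambda)}.$$
By (i), one side of $F$ has at most $100f$ terminals. The expected number of terminals chosen there is at most $200f/(L^{30}\Delta)\le f/(48\Lambda)$, so the
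probability that at least $f/(8\Lambda)$ are chosen is at most $2^{-f/(8\Lambda)}$.

By \ref{cuts}, the probability that any of these bad events occurs, for any cut, is at most
$$\sum_{j\ge1}2^{2(j+1)L}(L^7+2)e^{-j\lambda/(32\Lambda)}<1/2.$$
Also, the probability that some port is touched by more than $2L$ choices of terminals is at most $2^L2^{-2L}$. Fix an outcome in which none of this happens.
By Hall's theorem, we can select one chosen terminal from each of the $2n$ sets, all at different ports. This proves (3).

\medskip
It suffices to join the $n$ pairs of representatives by edge-disjoint paths of $\Gamma$ within $\bigcup E_j$. For such a path enters and leaves each of its
switches at two ports which are adjacent, and which by (3) are used by no other path. Let $D=O(L^2)$ bound the number of rounds in \ref{game} for sets of size at
most $2^L$. The last step uses greedy routing in an expander, as in~\cite{KR}.
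\step{4}{Given any $m\ge1$ of the pairs, and any $D$ of the sets $E_j$, at least $m/(192DL)$ of these pairs can be joined by edge-disjoint paths within these sets.}
Play the game of \ref{game} on the $2m$ representatives, using a new set $E_j$ in each round. By (3) and Menger's theorem, $E_j$ includes $m$ edge-disjoint paths
(possibly trivial) matching our two halves, and we take this as the opponent's matching. We obtain a graph $\Phi$ of maximum degree at most $D$, whose edges
represent edge-disjoint paths of $\Gamma$. Take a maximal collection of edge-disjoint paths in $\Phi$, each of length at most $24DL$, joining distinct pairs.
Let $E'$ be the set of their edges. We may assume that fewer than $m/2$ pairs are joined.

Start with $Y=\emptyset$. While $|Y|<m/2$, take an unjoined pair disjoint from $Y$. In $\Phi\setminus(E'\cup Y)$, the balls of radius $12DL$ about its two members
are disjoint, so one has at most $m$ vertices. Since $(1+1/(12D))^{12DL}\ge2^L$, some smaller concentric ball $N$ is left by at most $|N|/12$ edges of that graph.
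Add $N$ to $Y$. At the end $m/2\le|Y|<3m/2$. So at least $m/4$ edges of $\Phi$ leave $Y$, and at most $|Y|/12<m/8$ of them are not in $E'$.
Hence $|E'|\ge m/8$. This proves (4).

\medskip
After $192DL^2$ applications of (4) every pair is joined, and we have used $O(L^6)\le L^7$ of the sets $E_j$. This proves \ref{router}.~\bbox

\section{Tiles}
Gorsky, Stamoulis, Thilikos and Wiederrecht~\cite{GSTW} proved that graphs with no $K_t$ minor and no $\Gr_m$ minor have tree-width $O(t^2m+t^{2304})$.
We only need the following consequence, and only for polylogarithmic $t$.

\begin{thm}\label{rats}
There is an integer $d\ge1$ such that for all $t\ge2$ and $m\ge1$, every graph of tree-width at least $t^dm$ has a $K_t$ minor or a $\Gr_m$ minor.
\end{thm}

Throughout this section, $L$ is a sufficiently large integer, and $U$ is a set of at most $2^L/9$ vertices of a graph $G$, each of degree at most three in $G$.
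Let $a=30d+2$, let $c\ge1$ be an integer, and define
$$\alpha=1/(8L),\qquad r=cL^a,\qquad s=5rL^{30},\qquad q=sL.$$
We write $\partial S$ for the set of edges of $G$ with exactly one end in $S$. A set $S$ is {\em $\beta$-well-linked} if for every partition $(S_1,S_2)$ of $S$,
there are at least $\beta\min_i|\partial S\cap\partial S_i|$ edges between $S_1$ and $S_2$. A {\em cell} is a connected $\alpha$-well-linked set $C\subseteq U$ with
$|\partial C|\le s$. The {\em weight} of $S\subseteq C$ is $|\partial C\cap\partial S|$. The following is standard (see~\cite{CC16}, for instance).

\begin{thm}\label{decomp}
Every $S\subseteq U$ with $|\partial S|\le s$ can be partitioned into cells $C$ with $\sum|\partial C|\le2|\partial S|$.
\end{thm}
\Proof
Let $\phi(y)=y(L+\log y)$, and $\phi(0)=0$. Repeatedly split a set into its components, or along a partition showing that it is not $\alpha$-well-linked.
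In the second case, suppose that its $y$ boundary edges are divided as $y_1\le y_2$, and that $x<\alpha y_1$ edges are cut. Then $y_1+x\le y/\sqrt2$ and
$y_2+x\le y$, so
$$\phi(y_1+x)+\phi(y_2+x)\le\phi(y)+4xL-y_1/2\le\phi(y).$$
Thus neither kind of split increases the largest boundary, or the sum of $\phi(|\partial C|)$. Since $yL\le\phi(y)\le2yL$ for integers $0\le y\le2^L$, this proves
\ref{decomp}.~\bbox

Say a cell $C$ is {\em rich} if for every $I\subseteq\partial C$ with $|I|\ge\alpha r/4$, there is a model of $\Gr_c$ in $G[C]$ in which the branch set of every
outer vertex contains an end of an edge in $I$.

\begin{thm}\label{cell}
Let $C$ be a cell that is not rich, partitioned into connected ``parts'' each of weight at least $r$. Let $(u_1,u_1'),\ldots,(u_j,u_j')$ be pairs of vertices of $C$
(possibly $u_i=u_i'$), such that no part meets two of the pairs. Then the pairs can be joined by disjoint paths of $G[C]$.
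\end{thm}
\Proof
Let $(A,B)$ be a separation of $G[C]$ of order $x$. At most $3x$ edges join $V(A)\setminus V(B)$ to $V(B)$, so one of $V(A),V(B)$ has weight at most
$3x/\alpha+3x\le6x/\alpha$. Since $|\partial C|\ge r$, taking that side as the small side defines a tangle $\T$ in $G[C]$ of order $\lfloor\alpha r/18\rfloor$.
Let $t=40L^{30}$. By \ref{local}, \ref{rats} and the choice of $a$, there is a model in $G[C]$ of $\Gr_{640c}$ or of $K_t$, whose induced tangle agrees with $\T$
on separations of order less than $320c$ or $t/3$ respectively.

Suppose it is the grid. If $I\subseteq\partial C$ and $|I|\ge\alpha r/4$, then the set of ends in $C$ of edges in $I$ has weight more than $96c/\alpha$, and so
includes a free set of size $16c$. By \ref{tile}, $C$ is rich, a contradiction. So we have a model of $K_t$.

There are at most $s/r$ parts, so $2j\le t/4$. Choose $(A,B)\in\T$ of minimum order $z$ with all $u_i,u_i'$ in $V(A)$, and let $S=V(A\cap B)$. Then $z\le t/4$,
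and at least $t-z>2z$ branch sets are disjoint from $A$. They form a clique model in $B$. In the tangle that this induces in $B$, the set $S$ is free, since a member
$(A',B')$ showing otherwise would give $(A\cup A',B')\in\T$ of order less than $z$. By \ref{clique}, there are disjoint, pairwise adjacent, connected subgraphs of $B$,
one containing each vertex of $S$.

Since $V(A)$ has weight at most $6z/\alpha<r$, it includes no part. So from each $u_i$ there is a path $Q_i$ of $A$ to $S$, within the part containing $u_i$, and
meeting $S$ only in its last vertex. Define $Q_i'$ similarly. Paths belonging to different pairs are disjoint. If $Q_i$ meets $Q_i'$, we join $u_i,u_i'$ within
$Q_i\cup Q_i'$. Otherwise we join the last vertices of $Q_i,Q_i'$ through the two subgraphs of $B$ that contain them. This proves \ref{cell}.~\bbox

Now we can prove the alternative promised in the introduction. The extremal partition in its proof is a device from~\cite{CC16}.

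\begin{thm}\label{alt}
If $U$ is $1$-well-linked, then one of the following holds:
\begin{itemize}
\item[(a)] there is a rich cell $C$ such that $|\partial S|\ge\alpha r/2$ whenever $C\subseteq S\subseteq U$;
\item[(b)] for all disjoint sets $X_1,Y_1,\ldots,X_n,Y_n\subseteq\partial U$, each of size $q$, there are disjoint paths $P_1,\ldots,P_n$ of $G[U]$, where $P_i$ joins
an end of an edge in $X_i$ to an end of an edge in $Y_i$.
\end{itemize}
\end{thm}
\Proof
At most one component of $G[U]$ is incident with $\partial U$, so we may assume that $G[U]$ is connected. Partition $U$ into cells with $\sum|\partial C|$ minimum.
(Single vertices are cells, so this is possible.) From now on we refer only to the cells of this partition. By \ref{decomp}, we have:
\step{1}{If $S$ is a union of cells and $|\partial S|\le s$, then $\sum_{C\subseteq S}|\partial C|\le2|\partial S|$.}
Call a cell $C$ {\em thick} if $|\partial C|\ge r$, and {\em thin} otherwise.
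\step{2}{We may assume that no thick cell is rich.}
Let $C$ be thick and rich, and let $C\subseteq S\subseteq U$. Let $S'$ be the union of the cells that have at least half their weight in $S$. In passing from $S$ to $S'$,
the weight moved within a cell is at most $1/\alpha$ times the number of edges of $\partial S$ inside that cell. Hence $|\partial S'|\le|\partial S|/\alpha$.
If $|\partial S|<\alpha r/2$, then (1) gives $|\partial C|\le2|\partial S'|<r$, which is false. So (a) holds. This proves (2).

\medskip
Partition each thick cell into connected parts, each of weight between $r$ and $3r$. To do so, root a spanning tree at a leaf, and repeatedly remove a minimal set of weight
at least $r$ that consists of a vertex and its remaining descendants. Since degrees are at most three, each such set has weight at most $2r$. Add what is left over to the last set
removed.

Define a network $J$ as follows. Its vertices are the thin cells and the parts of the thick cells. Its terminals are the edges in $\partial U$. Its edges are the edges of $G$
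between different cells, together with $\lceil r/m\rceil$ {\em new} edges between every two parts of each thick cell, where $m$ is the number of parts of that cell.
Since $m\le s/r\le r$, each part is incident with at most $2r$ new edges. Hence all degrees are at most $\Delta=5r$, and the vertices arising from a cell $C$ have total volume
at most $3|\partial C|$. In particular $\vol(V(J))\le9|U|\le2^L$. Note that $s=L^{30}\Delta$ and $q=L^{31}\Delta$.
\step{3}{$J$ satisfies hypotheses (i) and (ii) of \ref{router}.}
Let $S\subseteq V(J)$ and $x=|\delta(S)|$. Move each thick cell to a side of $(S,\bar S)$ that contains at least half its parts. If $j$ parts of a cell are moved, then at least
$jr/2$ of its new edges are in $\delta(S)$. So at most $2x/r$ parts are moved, with total weight at most $6x$ and total volume at most $10x$. We obtain a partition of $U$ into two
unions of cells, with at most $7x$ edges between them. Since $U$ is $1$-well-linked, one of them is incident with at most $7x$ edges of $\partial U$; by symmetry we may assume it is
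the set $S'$ that arises from $S$. Thus $\tau(S)\le13x$, and $|\partial S'|\le14x$. If $14x\le s$, then (1) implies that $\vol(S)\le3\cdot28x+10x\le100x$. This proves (3).

\medskip
Given sets as in (b), take the paths of $J$ provided by \ref{router}. By shortcutting along new edges, we may assume that each visits each thick cell at most once, in one part or in two
consecutive parts. In each thick cell, \ref{cell} joins up the points where the paths enter and leave. Each thin cell is connected and is used by at most one path. So (b) holds. This
proves \ref{alt}.~\bbox

\section{The main proof}
We need one more result, due to Chekuri and Chuzhoy~\cite{CC15}.

\begin{thm}\label{sparse}
There is an integer $d'$ such that for all $w\ge2$, every graph of tree-width at least $w$ has a minor with maximum degree at most three, with at most $w^{d'}$ vertices, and with
tree-width at least $w/(\log2w)^{d'}$.
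\end{thm}

We can now prove \ref{main}, in the following form.

\begin{thm}\label{main2}
There is a constant $b$ for which the following holds. Let $1\le k\le g$, let $\T$ be a tangle in $G$ of order at least $g^2(\log4g)^b$, and let $Z$ be a free set of size $k$.
Then $\Gr_g$ has a model $\eta$ in $G$ such that
\begin{itemize}
\item each of $\eta(v_{11}),\ldots,\eta(v_{k1})$ contains a vertex of $Z$; and
\item no member of $\T$ of order less than $g$ has $\eta(R)$ in its small side, for any row $R$.
\end{itemize}
\end{thm}
\Proof
Let $L=\lceil\gamma\log4g\rceil$ and $w=g^2L^{a+d'+34}$, where $\gamma$ is a constant so large that $L$ is large enough for what follows, and $9w^{d'}\le2^L$ and $\log2w\le L$.
Choose $b$ such that $(\log4g)^bg^2\ge3w+3$ for all $g$. Let $G'$ be as in \ref{local}. By \ref{sparse}, $G'$ has a minor $H$ of maximum degree at most three, with at most $2^L/9$
vertices, and with a tangle of order $\theta\ge\frac23g^2L^{a+34}$. By \ref{local}, $Z$ is free in the tangle that this induces in $G$.

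Let $G^*$, $\T^*$ and $(A^*,B^*)$ be as provided by \ref{root}. Until the last two paragraphs we work in $G^*$. The vertices not in $A^*$ are vertices of $H$, and have degree at most
three, and $|\partial V(A^*)|\le3k$.

Call $W\subseteq V(G^*)$ {\em small} if $|\partial W|<\theta/2$ and $\T^*$ contains the separation whose small side consists of $W$ and all edges incident with $W$, and whose other
side is $G^*\setminus W$. Every subgraph with fewer than $\theta$ vertices is a small side in $\T^*$, and so the tangle axioms imply the following:
\begin{itemize}
\item no three small sets have union $V(G^*)$;
\item if $|\partial W|<\theta/2$, then $W$ or its complement is small; and consequently $W$ is small if it is covered by two small sets;
\item $V(A^*)$ is small, and so is $\{v\}$ for each vertex $v$ not in $A^*$.
\end{itemize}
A small set $W\supseteq V(A^*)$ is {\em tight} if no small superset has a smaller boundary. If $W$ is tight, then every set between $W$ and a small superset of $W$ has at least
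$|\partial W|$ boundary edges.

We will maintain a tight set $W$, with complement $U$, and a collection of disjoint connected subgraphs of $G^*[W]$, called {\em pieces}. The {\em reach} of a piece is the number of edges
of $\partial W$ incident with it. Each operation enlarges $W$, and uses some of the added vertices to enlarge pieces or to form new ones. Its {\em cost} is the increase in $|\partial W|$.
We will check below that $|\partial W|$ and $s$ always stay below $\theta/4$, so that the bound $\theta/2$ is never reached.

Initially, let $W$ be a small superset of $V(A^*)$ with $|\partial W|$ minimum. Since $Z$ is free, Menger's theorem gives $k$ disjoint paths of $G^*[W]$ from $Z$ to vertices incident with
$\partial W$. These are the {\em root pieces}. No other piece will meet $A^*$.
\step{1}{$U$ is $1$-well-linked.}
Otherwise there is a partition $(U_1,U_2)$ of $U$ such that $W\cup U_1$ and $W\cup U_2$ both have fewer than $|\partial W|$ boundary edges. Neither of them is small, so $U_1,U_2$ are both
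small. But $W\cup U_1\cup U_2=V(G^*)$, a contradiction. This proves (1).

\medskip
The next operation is familiar from proofs of the grid theorem, for instance~\cite{LS}.
\step{2}{Let $P$ be a piece of positive reach. At cost one we can increase the reach of $P$ by one, and at cost two we can create a new piece of positive reach, in each case without
decreasing the reach of any piece.}
Let $W'$ be a maximal small superset of $W$ with $|\partial W'|=|\partial W|$. By Menger's theorem there are $|\partial W|$ edge-disjoint paths from $W$ to the complement of $W'$, with
interiors in $W'\setminus W$. Their interiors are disjoint, since degrees there are at most three. Add each interior to the piece (if any) in which its path starts. Then the reaches with
respect to $W'$ equal the old reaches.

Let $v\notin W'$ have a neighbour in $P$. The set $W'\cup\{v\}$ is small, and every small proper superset of $W'$ has more than $|\partial W|$ boundary edges. So $v$ has one edge to $W'$
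and two edges leaving $W'\cup\{v\}$, and $W'\cup\{v\}$ is tight. Adding $v$ to $P$ proves the first assertion. For the second, first increase the reach of $P$, and then repeat the
argument, making $v$ a new piece instead. This proves (2).

\medskip
A {\em $c$-tile} is a model of $\Gr_c$ whose branch sets are pieces. Its {\em outer pieces} are those of the outer vertices. Given $c$, let $r,s,q$ be as in section 4.
\step{3}{Suppose that $|\partial W|>s$, and that \ref{alt}(a) holds for $U$ and $c$. Then at cost at most $s$ we can create a $c$-tile whose outer pieces all have positive reach, while the
reaches of the old pieces decrease by at most $s$ in total.}
Let $C$ be as in \ref{alt}(a). Its complement includes $W$ and has fewer than $|\partial W|$ boundary edges, so is not small. Hence $C$ is small, and so is $W\cup C$. Let $W'$ be a small
superset of $W\cup C$ with $|\partial W'|$ minimum. Then $W'$ is tight, and $|\partial W|\le|\partial W'|\le|\partial W|+s$.

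Let $C\subseteq S\subseteq W'\setminus W$. Since $|\partial(W\cup S)|\ge|\partial W|$, at least half the edges of $\partial S$ are not in $\partial W$, and there are at least $\alpha r/4$
such edges. By Menger's theorem, there are at least $\alpha r/4$ edge-disjoint paths from $C$ to the complement of $W'$ that avoid $W$.

Regard these paths as a flow with unit capacities, with $W\cup C$ as a single source and the complement of $W'$ as the sink, and augment it to a maximum flow. By the choice of $W'$, this has
value $|\partial W'|$. Augmenting paths do not return to the source, so they never remove flow from an edge leaving it. We obtain $|\partial W'|$ edge-disjoint paths, with disjoint interiors in
$W'\setminus(W\cup C)$, such that the set $I$ of their first edges that leave $C$ satisfies $\alpha r/4\le|I|\le s$. The other paths use at least $|\partial W|-s$ edges of $\partial W$.
Since $C$ is rich, $G^*[C]$ contains a model of $\Gr_c$ with an end of an edge of $I$ in every outer branch set. Make its branch sets into pieces, add the interior of each path to the piece
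(if any) in which the path starts, and replace $W$ by $W'$. This proves (3).

\medskip
Let $h$ be the least power of two greater than $2g$; so $h\le4g$.
\step{4}{There is a model of $\Gr_h$ in $G^*$ in which the branch sets of $v_{11},\ldots,v_{k1}$ meet $Z$, and no other branch set meets $A^*$.}
We proceed in stages $c=1,2,4,\ldots,h$. The aim of stage $c$ is to create $(h/c)^2$ disjoint $c$-tiles, so that their outer pieces and the root pieces all have positive reach.
For $c=1$ we use (2), at cost $2h^2$.

In stage $c\ge2$, call a piece {\em active} if it is a root piece, or an outer piece of a $(c/2)$-tile or $c$-tile that we have created. Use (2) to raise the reach of every active piece
to at least $4q$, and then apply \ref{alt}, as we may by (1). If (b) holds, stop the whole process. If (a) holds, create a $c$-tile by (3). Since $4q>s$, all active pieces still have
positive reach. Repeat until there are $(h/c)^2$ $c$-tiles.

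In stage $c$ there are at most $k+8h^2/c+4h^2/c\le13h^2/c$ active pieces. Each new tile costs at most $s$, and restoring the reach that it removes costs at most $s$. So the stage costs at most
$$4q\cdot13h^2/c+2s(h/c)^2\le54qh^2/c=270h^2L^{a+31}.$$
There are at most $L$ stages, so throughout the process $|\partial W|$ and $s$ are $O(g^2L^{a+32})$, and hence less than $\theta/4$, as required.

Suppose that we stop in stage $c$. Divide $\Gr_h$ into $(2h/c)^2$ square blocks of side $c/2$, and represent each by one of the $(c/2)$-tiles. We need a connection between two outer pieces for
each edge of $\Gr_h$ between different blocks, and, for $1\le i\le k$, a connection between the $i$th root piece and the piece representing $v_{i1}$. Each piece takes part in at most four
connections, and has reach at least $4q$. So we can reserve disjoint sets of $q$ edges of $\partial W$ for the ends of the connections, and \ref{alt}(b) provides them all, by disjoint paths in $U$.
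This gives the required model.

If we never stop, we finish with an $h$-tile. Choose one edge of $\partial W$ at each root piece, and one at each of the pieces representing $v_{11},\ldots,v_{k1}$. By (1) and Menger's theorem,
there are $k$ edge-disjoint paths with interiors in $U$, starting with the first $k$ edges and ending with the other $k$. Their interiors are disjoint, since degrees in $U$ are at most three.
Again we have the required model. This proves (4).

\medskip
Undo the contractions, to obtain a model $\eta'$ of $\Gr_h$ in $G$, and let $\eta$ be its restriction to the first $g$ rows and columns. Then $\eta$ satisfies the first bullet of the theorem.
Deleting the first column and last row from the model in (4) leaves a model of $\Gr_{h-1}$ in $G^*\setminus V(A^*)$, which is a subgraph of $H$. So the corresponding restriction of $\eta'$ lies
in $G'$. By \ref{local}, the tangle that it induces in $G$ agrees with $\T$ on separations of order less than $(h-1)/2$, and hence on those of order less than $g$.

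Suppose that $(A,B)\in\T$ has order less than $g$, and $\eta(R)\subseteq V(A)$ for some row $R$ of $\Gr_g$. The image under $\eta'$ of one of the first $g$ columns of $\Gr_h$ avoids
$V(A\cap B)$, and since it meets $\eta(R)$, it lies in $V(A)\setminus V(B)$. The image of one of the first $h-1$ rows also avoids $V(A\cap B)$; it meets the image of that column, and so it too lies in $V(A)$.
Thus $V(A)$ includes the image of a row of $\Gr_{h-1}$, and so $(A,B)$ is not in the tangle induced by $\Gr_{h-1}$, a contradiction. This proves \ref{main2}.~\bbox

\end{document}
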